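\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\def\Q{{\bf Q}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\Pr{{\bf P}}
\def\M{{\mathcal M}}
\def\LV{{\Lambda V}}
\def\ve{\varepsilon}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[The local monodromy as a diffeomorphism]{The local monodromy as a diffeomorphism:\\ a criterion for finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $f:X\to S$ be a projective degeneration over a disk, with $X$ smooth, special fibre $Y$, and smooth fibre $F$ of dimension $d$. A turn around the origin gives a diffeomorphism $\varphi$ of $F$, well defined up to isotopy. After a base change $\varphi$ acts unipotently on $H=H^*(F)$, and the logarithm $N$ of this action can be computed on the special fibre. Following a suggestion of Kato, Consani \cite{Co} represented the powers of $N$ by algebraic cycles for semistable degenerations with at worst triple points. The delicate part of her work concerns products, and Bloch's appendix to it describes the cap action of $H^*(Y)$ on $H_*(Y)$.

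In this paper we show that this action carries a second monodromy invariant, and that the two invariants together decide whether $\varphi$ has finite order. In other words, they decide whether a base change makes the family differentiably trivial over the punctured disk.

Assume that $F$ is simply connected and $d\ge3$. If $N\ne0$, then $\varphi$ has infinite order. If $N=0$, the Clemens--Schmid sequence reads
\[
0\to H^{*-2}\to H_{2d+2-*}(Y)\overset{\partial}\to H^*(Y)\to H^*\to0 .
\]
Two classes $u=\partial z$ and $u'$ which vanish on $F$, and whose degrees add up to $2d+2$, have a \emph{local height} $\langle u,u'\rangle=\int_zu'$. This is the term which the special fibre contributes to the height pairings of Beilinson and Bloch \cite{Be,Bl}. Write $H=P/I$ with $P$ a free graded-commutative algebra, and lift $P\to H$ to a homomorphism $\sigma:P\to H^*(Y)$. Our main result, Theorem~\ref{main}, says that \emph{$\varphi$ has finite order in $\pi_0\Diff(F)$ if and only if $N=0$ and}
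\begin{equation}\label{crit}
\sum_j\langle\sigma r_j,\sigma r_j'\rangle=0\quad\text{whenever}\quad r_j,r_j'\in I,\quad\sum_jr_jr_j'=0\ \text{ in }P^{2d+2}.
\end{equation}
\emph{This happens exactly when a power of $\varphi$ is homotopic to the identity, and exactly when $X\smallsetminus Y$ is a formal space.} Algebraicity is essential here: a quintic threefold has diffeomorphisms of infinite order which are homotopic to the identity \cite{KS,Ha2}.

For complete intersections \eqref{crit} is empty, so that $N$ alone decides. For threefolds it is a condition on the quadratic relations in $H^2(F)$. It can fail: in \S\ref{examples} we find a Dehn twist of infinite order about a null-homologous vanishing cycle in a rational threefold, and a degeneration of Calabi--Yau threefolds with $N=0$ and $\varphi$ of infinite order. In \S\ref{global} we characterize the families over a curve whose whole monodromy group in $\pi_0\Diff(F)$ is finite.

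The model for these results is the theorem of Asada, Matsumoto and Oda \cite{AMO}, by which the monodromy of a stable degeneration of curves is detected on the three-step nilpotent quotient of $\pi_1$. Our tools are Sullivan's theory of mapping class groups \cite{Su} (see Hain's account \cite{Ha2}) and the mixed Hodge theory of homotopy types \cite{Mo,DH,Ha1,Na}. Several related ideas are in the literature. Formality of a mapping torus is known to exclude unipotent Jordan blocks \cite{PS,BFM}. For threefolds, the sum in \eqref{crit} has the shape of the Bianchi--Massey tensor of Crowley and Nordstr\"om \cite{CN}. A similar reduction to triple products occurs for Sasakian manifolds \cite{BFMT}. That the Hodge theory of the homotopy type can be richer than that of the cohomology was found in \cite{CCM}, and Magalh\~aes \cite{Ma} has developed an obstruction theory for this phenomenon. To our knowledge the criterion itself is new.

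We work over $\C$ and prove nothing about the monodromy--weight conjecture in mixed characteristic, which is assumed in the arithmetic part of \cite{Co}. Our method also says nothing about isotopy when $d=2$; for that case see \cite{YZ}.

\section{Notations and tools from rational homotopy theory}\label{tools}

This section fixes the notation, states the results we quote, and translates finiteness of order into a property of a minimal model. Cohomology and minimal models have complex coefficients unless we say otherwise. The total Pontryagin class is denoted by $p$.

A \emph{degeneration} $f:X\to S$ is the restriction, over a small closed disk $S$, of a projective morphism from a smooth variety to a smooth curve. We assume that $f$ is smooth outside $Y=f^{-1}(0)$, and that its smooth fibre $F$ is connected, simply connected and of dimension $d\ge3$. The manifold $X$ retracts onto $Y$, and its boundary $L$ is the mapping torus of $\varphi$. It is homotopy equivalent to $X\smallsetminus Y$. The degeneration is \emph{unipotent} if $\varphi$ acts unipotently on $H=H^*(F)$. This can always be achieved by a base change followed by a resolution of singularities, which replaces $\varphi$ by a power.

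\subsection*{Models of bundles}
Let $E\to B$ be a bundle whose fibre $F$ is a simply connected closed manifold. Suppose that $B$ is homotopy equivalent to a finite wedge of circles and that the monodromy on $H^*(F)$ is unipotent. Write the minimal model of $E$ as
\[
\M=\Lambda Z\otimes\LV,
\]
with $Z$ in degree one and $V$ in degrees $\ge2$. Then $\Lambda Z$ is the minimal model of $B$, and $(\LV,d_0)=\M/(Z)$ is that of $F$. A loop $\gamma$ in $B$ is modelled by a map $\Lambda Z\to\Lambda\theta$, $x\mapsto\gamma(x)\theta$, with $\theta$ of degree one. The pullback of $E$ to this loop has the model $\Lambda\theta\otimes_{\Lambda Z}\M$. For these facts see \cite[Ch.~20]{Hal}.

When $B$ is a circle we have
\begin{equation}\label{model}
\M=\Lambda\theta\otimes\LV,\qquad d=d_0+\theta\nu,
\end{equation}
where $\nu$ is a derivation of degree zero commuting with $d_0$. We say that $\M$ \emph{splits} if $\M\to\LV$ has a section $\rho$ as a morphism of differential graded algebras. The algebra sections are the maps $\rho=1+\theta h$, with $h$ a derivation of degree $-1$. Such a map commutes with the differentials exactly when
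\begin{equation}\label{cob}
\nu=d_0h+hd_0 .
\end{equation}
Thus $\M$ splits if and only if $\nu$ is a coboundary.

\begin{lem}\label{lift}
Let $\ve:\LV\to(H,0)$ be a quasi-isomorphism, and let $\nu$ be a derivation of degree zero commuting with $d_0$. Suppose that $\ve\nu=\bar hd_0$ for an $\ve$-derivation $\bar h:\LV\to H$ of degree $-1$. Then \eqref{cob} has a solution $h$ with $\ve h=\bar h$.
\end{lem}

\begin{proof}
The map $\ve$ is onto and its kernel is acyclic. We define $h$ on generators by induction on the degree. Let $v\in V$. Since $d_0v$ involves only generators of smaller degree, $h(d_0v)$ is defined and \eqref{cob} holds on $d_0v$. Choose $w$ with $\ve w=\bar hv$. Then $\nu v-hd_0v-d_0w$ is a cocycle in $\Ker\ve$, so it equals $d_0w'$ with $w'\in\Ker\ve$. Put $hv=w+w'$.
\end{proof}

\subsection*{Weights}
The cohomology of $L$ has a mixed Hodge structure. The cup product and the map $H^*(Y)\to H^*(L)$ respect it, and the class $\theta$ coming from the circle has weight two \cite{DH,Na}. We use the following form of the mixed Hodge theory of homotopy types.

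\begin{thm}\label{weights}
Let $E$ be a connected smooth complex variety, or the boundary $L$ of a unipotent degeneration. The minimal model of $E$ has a multiplicative grading by weights, preserved by the differential, which induces a splitting of the weight filtration of $H^*(E)$.
\end{thm}

For varieties this is due to Morgan \cite{Mo}. For $L$ the multiplicative mixed Hodge complex is constructed in \cite{DH,Na}; the passage from such a complex to a graded model is treated in general in \cite{CG,CH}. We always choose homogeneous generators. The \emph{excess} of an element is its weight minus its degree, so that the differential lowers the excess by one. Subscripts on $V$ and $\LV$ denote the excess.

\begin{lem}\label{excess}
Suppose that $(\LV,d_0)$ is graded by weights and that $H^k(\LV)$ has weight $k$ for all $k$. Then $V=\bigoplus_{e\ge0}V_e$. Putting $P=\Lambda V_0$, we have an exact sequence
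\[
\cdots\to(\LV)_2\overset{d_0}\to(\LV)_1=V_1\otimes P\overset{d_0}\to P\overset{\ve}\to H\to0 .
\]
Extended by zero in positive excess, $\ve$ is a quasi-isomorphism $\LV\to H$.
\end{lem}

\begin{proof}
Suppose that $v$ is a generator of negative excess, of the least possible degree. Then $d_0v$ has negative excess and involves only generators of smaller degree, so it vanishes. By minimality $v$ is not exact, and this contradicts the hypothesis. The rest says that the cohomology lies in excess zero.
\end{proof}

\subsection*{Mapping class groups}
Let $F$ be a simply connected closed manifold of real dimension at least six. Let $T_\varphi$ be the mapping torus of a diffeomorphism $\varphi$. A homotopy from $\varphi$ to the identity gives a retraction $r:T_\varphi\to F$, whose \emph{distortion} is
\[
D(r)=p(T_\varphi)-r^*p(F)\in\theta\cdot\bigoplus_iH^{4i-1}(F,\Q).
\]
For $\varphi=\mathrm{id}$ this defines a homomorphism $D$ on $\pi_1(\Map(F,F),\mathrm{id})$.

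\begin{thm}[Sullivan {\cite[\S13]{Su}}; see also \cite{Ha2}]\label{sullivan}
The group $\pi_0\Diff(F)$ maps with finite kernel to an arithmetic group, so its torsion subgroups are finite. If $\varphi$ is homotopic to the identity and $D(r)$ lies in the $\Q$-span of $D(\pi_1(\Map(F,F),\mathrm{id}))$, then $\varphi$ has finite order in $\pi_0\Diff(F)$.
\end{thm}

\begin{prop}\label{top}
Suppose that $\varphi$ acts unipotently on $H^*(F)$, and let $\M$ be the model \eqref{model} of $T_\varphi$.
\begin{enumerate}
\item If a power of $\varphi$ is homotopic to the identity, then $\M$ splits.
\item If $\M$ has a section $\rho$ which carries $p(F)$ to $p(T_\varphi)$, then $\varphi$ has finite order in $\pi_0\Diff(F)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The model of $T_{\varphi^k}$ is \eqref{model} with $\nu$ replaced by $k\nu$. A retraction $T_{\varphi^k}\to F$ gives a map from $\LV$ to this model. Its composite with the projection to $\LV$ is a quasi-isomorphism of a minimal algebra, hence an automorphism. So there is a section, and $k\nu$ is a coboundary.

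(2) In terms of the rational minimal model, the conditions on $h$ form a system of linear equations with rational coefficients, each in finitely many unknowns. A $\Q$-linear projection $\C\to\Q$ turns a complex solution into a rational one. Thus the rationalization $\ell:F\to F_\Q$ extends to a map $r:T_\varphi\to F_\Q$ with $r^*p(F)=p(T_\varphi)$.

The map $\Map(F,F)\to\Map(F,F_\Q)$ is finite-to-one on components and is a rationalization on each of them \cite[Ch.~II]{HMR}. Since $\ell\varphi\simeq\ell$, a power of $\varphi$ is homotopic to the identity. Replace $\varphi$ by this power, pull $r$ back, and choose a retraction $r_1:T_\varphi\to F$. Both $r$ and $\ell r_1$ are paths from $\ell$ to $\ell\varphi$ in $\Map(F,F_\Q)$. They differ by an element
\[
\lambda\in\pi_1(\Map(F,F_\Q),\ell)=\pi_1(\Map(F,F),\mathrm{id})\otimes\Q .
\]
Hence $D(r_1)=r^*p(F)-r_1^*p(F)=\pm D(\lambda)$, and Theorem~\ref{sullivan} applies.
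\end{proof}

\section{The Clemens--Schmid sequence and the heights of relations}\label{heights}

Throughout this section $f$ is a unipotent degeneration with $N=0$. We define the secondary class and express its vanishing in terms of heights. Put
\[
A=H^*(X)=H^*(Y),\qquad M=H^*(X,L)\simeq H_{2d+2-*}(Y).
\]
Let $\partial:M\to A$ be the natural map and $\delta:H^{*-1}(L)\to M$ the connecting map. The $A$-module structure on $M$ is the cap product, and
\begin{equation}\label{peiffer}
z\cdot\partial z'=z\cdot z'=\partial z\cdot z'\qquad(z,z'\in M).
\end{equation}
Since $N=0$, the Wang sequence gives $H=H^*(L)/\theta H^*(L)$, and multiplication by $\theta$ identifies $H$ with $\theta H^*(L)$. We define $\iota:H^{*-2}\to M$ by $\iota(a)=\delta(\theta a)$. This map is linear for the right action of $A$.

\begin{lem}\label{pure}
The quotient $H^k$ of $H^k(L)$ is pure of weight $k$. The image of $A^k$ in $H^k(L)$ is $W_kH^k(L)$, and it maps isomorphically onto $H^k$. The sequence
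\begin{equation}\label{CS}
0\to H^{*-2}\overset{\iota}\to M\overset{\partial}\to A\to H\to0
\end{equation}
is exact.
\end{lem}

\begin{proof}
By the local invariant cycle theorem \cite[6.2.9]{BBD}, the map $H^k(Y)\to H^k$ is onto. So $H^k$ has weights at most $k$, and $H^{2d}$ has weight $2d$. Poincar\'e duality on $F$ now gives purity. It follows that $\theta H^{k-1}$ has weight $k+1$, so $W_kH^k(L)$ maps isomorphically onto $H^k$. The image of $A^k$ lies in $W_kH^k(L)$ and maps onto $H^k$, whence the second assertion. The third follows from the exact sequence of the pair $(X,L)$.
\end{proof}

Let $J=\partial M=\Ker(A\to H)$. For $u,u'\in J$ of total degree $2d+2$, define
\[
\langle u,u'\rangle=\int_Xz\cdot u',\qquad\text{where }\partial z=u.
\]
By \eqref{peiffer} this does not depend on $z$. Stokes' formula gives
\begin{equation}\label{stokes}
\int_X\iota(a)\cdot b=\pm\int_Fa\cdot b|_F\qquad(a\in H,\ b\in A).
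\end{equation}

A \emph{presentation} is a homomorphism $\sigma:P\to A$ from a free graded-commutative algebra on generators of positive degree, such that $P\to H$ is onto. Let $I$ be the kernel of $P\to H$. Pulling back the extension $0\to H\to M\to J\to0$ along $\sigma:I\to J$ gives the \emph{secondary monodromy class}
\[
\kappa\in\Ext^1_P(I,H),
\]
of degree $-2$. In the language of \cite{LS}, it is the class of the two-term extension \eqref{CS} of the algebra $H$. It vanishes exactly when there is a right $P$-linear map $\tau:I\to M$ of degree zero with $\partial\tau=\sigma$.

\begin{prop}\label{kappa}
The vanishing of $\kappa$ does not depend on the presentation. It is equivalent to \eqref{crit}, that is, to the existence of a linear form $\Phi$ on $P^{2d+2}$ such that
\[
\langle\sigma r,\sigma r'\rangle=\Phi(rr')
\]
for all $r,r'\in I$ of total degree $2d+2$.
\end{prop}

\begin{proof}
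Suppose that $\tau$ exists for $\sigma$, and let $\sigma':P'\to A$ be another presentation. There is a homomorphism $P'\to P$ over $H$. Composing $\sigma$ and $\tau$ with it, we may assume that $P=P'$ and that $\sigma'-\sigma$ takes values in $J$. Make $A\oplus M$ into a graded-commutative algebra by
\[
(a,z)(a',z')=(aa',\,az'+za'+zz').
\]
The maps $(a,z)\mapsto a$ and $(a,z)\mapsto a+\partial z$ are homomorphisms. As $P$ is free, there is a homomorphism $(\sigma,\mu):P\to A\oplus M$ with $\sigma'=\sigma+\partial\mu$. Put $\tau'=\tau+\mu$ on $I$. Then $\partial\tau'=\sigma'$. For $r\in I$ and $x\in P$, \eqref{peiffer} gives $\sigma(r)\mu(x)=\tau(r)\mu(x)$, and so
\[
\tau'(rx)=\tau'(r)\sigma(x)+\tau'(r)\mu(x)=\tau'(r)\sigma'(x).
\]
This proves the first assertion.

Note that $P^{2d+2}=I^{2d+2}$. If $\tau$ exists, then $\Phi=\int_X\tau$ has the required property.

Conversely, suppose that $\Phi$ is given. Let $r\in I^k$, and choose $z$ with $\partial z=\sigma r$. The linear form $x\mapsto\Phi(rx)-\int_Xz\,\sigma(x)$ on $P^{2d+2-k}$ vanishes on $I$, so it descends to $H^{2d+2-k}$. By \eqref{stokes} and Poincar\'e duality, there is a unique $\tau(r)\in z+\iota(H^{k-2})$ such that
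\[
\int_X\tau(r)\sigma(x)=\Phi(rx)\qquad\text{for all }x\in P^{2d+2-k}.
\]
Thus $\tau(r)$ is characterized by these equations and by $\partial\tau(r)=\sigma r$. For $y\in P$, the element $\tau(r)\sigma(y)$ satisfies the conditions which characterize $\tau(ry)$. Hence $\tau$ is $P$-linear.
\end{proof}

\section{The secondary class as the obstruction to finite order}

We now prove the main result. The weights force $\nu$ to lower the excess by exactly two. It therefore determines a map from the syzygies of $H$ to $H$, and we identify this map with $\kappa$. The distortion, on the other hand, lies in the wrong weight to be nonzero.

\begin{thm}\label{main}
Let $f:X\to S$ be a unipotent degeneration with simply connected fibres of dimension $d\ge3$. The following conditions are equivalent.
\begin{enumerate}
\item[(a)] The monodromy $\varphi$ has finite order in $\pi_0\Diff(F)$.
\item[(b)] A power of $\varphi$ is homotopic to the identity.
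\item[(c)] The space $X\smallsetminus Y$ is formal.
\item[(d)] $N=0$ and $\kappa=0$.
\item[(e)] $N=0$, and \eqref{crit} holds for one, or equivalently every, presentation.
\end{enumerate}
\end{thm}

\begin{proof}
Conditions (d) and (e) are equivalent by Proposition~\ref{kappa}. We compare each of (a)--(d) with the splitting of the minimal model $m:\M\to\Omega^*(L)$, where $\Omega^*$ denotes smooth complex forms. Grade $\M$ as in Theorem~\ref{weights}. Then $\theta$ has weight two, so $\nu$ lowers weight and excess by two.

If $\M$ splits, then $H^*(L)\to H$ is onto and $N=0$. Whenever $N=0$, Lemma~\ref{pure} shows that Lemma~\ref{excess} applies to $\LV$, and we use its notation.

\smallskip
\emph{Step 1: conditions} (a) \emph{and} (b). Clearly (a) implies (b), and (b) implies that $\M$ splits by Proposition~\ref{top}(1). Suppose that $\M$ splits. In \eqref{cob} we may replace $h$ by its component of weight $-2$. The section $\rho=1+\theta h$ then preserves weights, so $\rho(p_i(F))\in W_{4i}H^{4i}(L)$. The class $p_i(L)$ is the restriction of $p_i(X)$, so it lies in the same space. Both classes restrict to $p_i(F)$, and by Lemma~\ref{pure} they are equal. Proposition~\ref{top}(2) gives (a).

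\smallskip
\emph{Step 2: condition} (c). If $\M$ splits, it is isomorphic to the tensor product of $\Lambda\theta$ and $(\LV,d_0)$. It is then formal, by means of $\ve$.

Conversely, let $\psi:\M\to H^*(L)$ be a morphism inducing the identity on cohomology. Adjoin a variable $u$ of degree zero with $du=\theta$. Both $\M$ and $\Lambda(\theta,u)$ are semifree over $\Lambda\theta$, and $\Lambda(\theta,u)\to\C$ is a quasi-isomorphism. We therefore have quasi-isomorphisms
\[
\LV\longleftarrow\M[u]\longrightarrow H^*(L)[u].
\]
The $\Lambda\theta$-module $H^*(L)$ is a sum of free modules and trivial modules. A trivial summand would contribute the infinite-dimensional space $\C[u]$ to the cohomology. Hence $H^*(L)$ is free, and $H=H^*(L)/\theta H^*(L)$. This forces $N=0$.

By Lemma~\ref{pure} we now have $H^*(L)=\Lambda\theta\otimes H$ as algebras. On $\LV$ write $\psi=\ve'-\theta\bar h$. Then $\ve':\LV\to H$ is a quasi-isomorphism and $\bar h$ is an $\ve'$-derivation. The equation $\psi d=0$ gives $\ve'\nu=\bar hd_0$. By Lemma~\ref{lift}, $\M$ splits.

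\smallskip
\emph{Step 3: condition} (d). We may assume $N=0$. A generator $v\in V_0$ is closed in $\M$, and by Lemma~\ref{pure} its class comes from $X$. So $m(v)$ extends to a closed form on $X$. These extensions define a homomorphism $\tilde\sigma$ from $P=\Lambda V_0$ to closed forms, and hence a presentation $\sigma:P\to A$, with $I=d_0(\LV)_1$.

Extend the forms $m(y)$, for $y$ in a basis of $V_1$, to forms $\lambda(y)$ on $X$. Define $\lambda$ on $(\LV)_1=V_1\otimes P$ by $\lambda(yx)=\lambda(y)\tilde\sigma(x)$. Since $\nu$ vanishes in excess one, for $w\in(\LV)_1$ the closed form
\[
\tilde\sigma(d_0w)-d\lambda(w)
\]
restricts to zero on $L$. Let $\tau_1(w)\in M$ be its class. The map $\tau_1$ is right $P$-linear, and $\partial\tau_1=\sigma d_0$.

Now let $c\in(\LV)_2$. The class $\tau_1(d_0c)$ is represented by $-d\lambda(d_0c)$. The form $\lambda(d_0c)$ extends the closed form
\[
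m(d_0c)=dm(c)-m(\theta\,\nu c).
\]
By the definition of the connecting map,
\begin{equation}\label{key}
\tau_1(d_0c)=\delta[m(\theta\,\nu c)]=\iota(\ve\nu c).
\end{equation}

By \eqref{CS}, the $P$-linear lifts of $\sigma d_0$ to $M$ are the maps $\tau_1-\iota\bar h$, where $\bar h:(\LV)_1\to H$ is $P$-linear of degree $-1$. Such a lift factors through $I$ exactly when it kills $\Ker d_0=d_0(\LV)_2$. By \eqref{key}, therefore, $\kappa=0$ if and only if
\[
\ve\nu=\bar hd_0\quad\text{on }(\LV)_2
\]
for some $\bar h$. Extended by zero, these maps $\bar h$ are precisely the $\ve$-derivations of degree $-1$ and weight $-2$. Both sides of the equation vanish outside excess two. If it has a solution, then $\M$ splits by Lemma~\ref{lift}. If $\M$ splits, then $\bar h=\ve h$ is a solution, with $h$ as in Step 1.
\end{proof}

\begin{cor}
Suppose that $H=P/I$ with $I^k=0$ for $k\le d+1$. Then the monodromy of any degeneration of $F$ has finite order in $\pi_0\Diff(F)$ if and only if it has finite order on $H$. This applies to all smooth complete intersections of dimension at least three.
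\end{cor}

\begin{proof}
Of two relations of total degree $2d+2$, one has degree at most $d+1$. So \eqref{crit} is empty. The cohomology of a complete intersection is generated by the hyperplane class and by the primitive classes of degree $d$, with no relation below degree $d+2$.
\end{proof}

\begin{cor}
Let $f$ be a unipotent degeneration of simply connected threefolds. Put $R=\Ker(\Sym^2H^2\to H^4)$, and choose a linear lift $\sigma:H^2\to H^2(Y)$, which is possible when $N=0$. Then $\varphi$ has finite order if and only if $N=0$ and the linear form $r\cdot r'\mapsto\langle\sigma r,\sigma r'\rangle$ vanishes on
\[
\Ker(\Sym^2R\to\Sym^4H^2).
\]
The second condition is automatic if $b_2(F)\le2$.
\end{cor}

\begin{proof}
By hard Lefschetz we may take $P=\Sym H^2\otimes\bigwedge H^3$. Then $I^k=0$ for $k\le3$, and $I^4=R$. If $b_2\le2$, then $\dim R\le1$ and the kernel is zero.
\end{proof}

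\section{Double points and Calabi--Yau degenerations}\label{examples}

We first specialize the criterion to a double point, where it complements the Picard--Lefschetz formula. We then show that $\kappa$ can be nonzero.

Suppose that $f$ has a single critical point, which is nondegenerate, so that $\varphi$ is the Dehn twist about the vanishing cycle. Suppose also that this cycle is zero in $H_d(F,\Q)$. Then $\varphi$ acts trivially on $H$. The vanishing cycle sequence shows that $J$ is a line $\C u$ in degree $d+1$. For $r\in I^{d+1}$ write $\sigma r=e(r)u$.

\begin{cor}
The Dehn twist $\varphi$ has finite order if and only if $\sum e(r_j)e(r_j')=0$ whenever $r_j,r_j'\in I^{d+1}$ and $\sum r_jr_j'=0$.
\end{cor}

\begin{proof}
It is enough to see that $\langle u,u\rangle\ne0$. The pairing of $M$ with $A$ is perfect. By \eqref{stokes} and a dimension count, the annihilator of $J$ is $\iota(H)=\Ker\partial$. So the height pairing on $J$ is nondegenerate.
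\end{proof}

Our examples are fibre products. Let $g_i:S_i\to\Pr^1$, $i=1,2$, be smooth projective surfaces fibred in connected curves. Assume that $\infty$ is a regular value of both maps, and that $0$ is their only common critical value. Consider
\[
X=\{(x_1,x_2,t)\in S_1\times S_2\times S:\ g_1(x_1)=g_2(x_2)+t\}.
\]
Where $g_1\neq\infty$, this is the graph of $g_1-g_2$. Where $g_1=\infty$, it is smooth over $S$. So $X$ is smooth, and for a small disk $S$ the only singular fibre is the one over $t=0$.

\begin{prop}\label{product}
Suppose that each $g_i$ has a reducible fibre over $0$ and a second reducible fibre, and that $F$ is simply connected. Then no nonzero power of $\varphi$ is homotopic to the identity.
\end{prop}

\begin{proof}
Choose a component $D$ of $g_1^{-1}(0)$ and a component $D'$ of the second reducible fibre of $g_1$. Both have negative self-intersection. Let $a,a'$ be real multiples of their classes with self-intersection $-1$. Define $E,E'$ and $b,b'$ on $S_2$ in the same way, and pull the four classes back to $X$. There they satisfy
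\[
a^2-a'^2=b^2-b'^2=0,\qquad ab'=a'b=a'b'=0.
\]
The last three equations hold because the corresponding divisors are disjoint in $X$. The inverse images of $D$ and $E$ meet transversally in $D\times E\subset Y$, and near this surface $X$ is open in $S_1\times S_2$. Hence $ab=\partial z$, where $z\in H^4(X,L)$ is a multiple of $[D\times E]$ with
\[
\int_Xz^2=(-1)(-1)=1 .
\]

Make a base change of degree $k$ and resolve, so as to obtain a unipotent degeneration. All these equations pull back, and the last integral becomes $k$. If $N\ne0$ we are done. If $N=0$, take a presentation which has $a,a',b,b'$ among its free generators. The six quadrics in the identity
\[
(a^2-a'^2)(b^2-b'^2)=(ab)^2-(ab')^2-(a'b)^2+(a'b')^2
\]
belong to $I$. The heights of the terms are all zero, except that $\langle ab,ab\rangle=k$. So \eqref{crit} fails, and Theorem~\ref{main} applies.
\end{proof}

\begin{ex}[A Dehn twist]
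Let each $S_i$ be the blow-up of $\Pr^1\times\Pr^1$ at two points, lying over $0,1$ for $g_1$ and over $0,-1$ for $g_2$. Then $F$ is the blow-up of $\Pr^1\times S_2$ along two disjoint smooth rational curves. It is a rational threefold with $H_3(F,\Z)=0$. The map $f$ has one critical point, with local equation $t=xy-zw$. So $\varphi$ is the Dehn twist about a null-homologous vanishing sphere. It acts trivially on $H^*(F,\Z)$ and has infinite order, even up to homotopy. Products with projective spaces give cohomologically trivial monodromies of infinite order in every dimension $d\ge3$.
\end{ex}

\begin{ex}[Calabi--Yau threefolds]
Let $S_1$ and $S_2$ be the relatively minimal rational elliptic surfaces
\[
y^2=x^3+s^3(s-1)^3,\qquad y^2=x^3+s^2(s+1)^4 .
\]
Their singular fibres have types $I_0^*,I_0^*$ and $IV,IV^*$ respectively, and all four are reducible. The fibre $F$ is one of Schoen's threefolds \cite{Sc}, and its canonical bundle is trivial by adjunction. The map $F\to\Pr^1$ has a section, so $\pi_1(F)$ is generated by the fundamental groups of the two elliptic factors of a general fibre. Each of these dies near an additive fibre. Hence $F$ is simply connected, and $\varphi$ has infinite order.

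Let us check that $N=0$. The local system $H^*(X_t)$ on the $t$-line is semisimple \cite[4.2.6]{De}. It is therefore a direct sum of subquotients of the terms of the Leray spectral sequence of $X_t\to\Pr^1$. The sheaves $R^0g_{i*}\C$ and $R^2g_{i*}\C$ are built from constant sheaves and skyscrapers. The sheaves $R^1g_{i*}\C$ are sums of rank one local systems of finite order, extended by zero. By the K\"unneth formula, the only terms whose constituents can have infinite monodromy come from $R^1g_{1*}\C\otimes R^1g_{2*}\C$. They are the rank two hypergeometric systems of the integrals
\[
\int s^{-1/2}(s-1)^{-1/2}(s-t)^{\pm1/3}(s-t+1)^{\pm2/3}\,ds .
\]
Their two exponents at $t=0$ differ by $\frac12\pm\frac13$ modulo $\Z$, so their local monodromy is semisimple. Thus $\varphi$ has finite order on $H$.
\end{ex}

\section{The monodromy group of a family over a curve}\label{global}

In this section $f:X\to B$ is a smooth projective morphism onto a smooth connected affine curve, with simply connected fibre $F$ of dimension $d\ge3$. Besides the local classes there is one further obstruction, which comes from the part of weight one of $H^1(B)$.

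\begin{thm}\label{glob}
The image of $\pi_1(B)\to\pi_0\Diff(F)$ is finite if and only if the following two conditions hold.
\begin{enumerate}
\item At each point at infinity of $B$, the degeneration obtained after a base change making it unipotent has $N=0$ and $\kappa=0$.
\item After a finite \'etale base change, the restriction $H^*(X)\to H^*(F)$ has a section $s$ as a morphism of graded algebras, with $s(p(F))=p(X)$.
\end{enumerate}
\end{thm}

\begin{proof}
If the image is finite, (1) follows from Theorem~\ref{main}. The bundle is then differentiably trivial over a finite cover of $B$, since $B$ is homotopy equivalent to a graph. This gives (2).

Assume (1) and (2), and replace $B$ by the cover in (2). The monodromy on $H$ is now trivial. Grade the minimal model $\M=\Lambda Z\otimes\LV$ of $X$ by Theorem~\ref{weights}. The cohomology of a smooth compactification of $X$ maps onto $H$ \cite[4.1.1]{De}, so Lemma~\ref{excess} applies to $\LV$.

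Let $Z(w)$ be the part of $Z$ of weight $w$. The cocycles in $Z$ form $H^1(B)$, which has weights one and two. By the inductive construction of $\Lambda Z$ from $H^1(B)$, each $Z(w)$ is finite-dimensional, and it is zero for $w\le0$. Letting $x$ run over a homogeneous basis of $Z$, write
\[
dv=d_0v+\sum_xx\,\nu_xv\pmod{\Lambda^{\ge2}Z\otimes\LV}.
\]
Each $\nu_x$ is a derivation commuting with $d_0$, and it lowers weights by the weight of $x$.

\smallskip
\emph{Weight one.} The part of $\M$ of excess zero is $\Lambda Z(1)\otimes P$, and it consists of cocycles. The subspace $\Lambda^{\ge2}Z(1)\otimes P$ consists of coboundaries, because $H^2(B)=0$. The class $p_i(X)$ extends to a smooth compactification, so it has excess zero. We represent it by
\[
q_i+\sum_{x\in Z(1)}x\,q_{i,x},\qquad q_i,\,q_{i,x}\in P.
\]
The projection of $H^*(X)$ onto its part of excess zero is a homomorphism compatible with restriction to $F$. So we may assume that $s$ takes values in that part. Choosing representatives of $s(\ve v)$ for $v$ in a basis of $V_0$, we find derivations $h_x$ of $P$ of degree $-1$ such that
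\[
s(\ve a)=\Big[a+\sum_{x\in Z(1)}x\,h_xa\Big]\qquad(a\in P).
\]
Take $a=d_0y$ with $y\in V_1$, and subtract the coboundary $dy$. We see that $\sum x\,(h_xd_0y-\nu_xy)$ is exact. Taking $a=q_i$ shows that $\sum x\,(h_xq_i-q_{i,x})$ is exact. By the Leray--Hirsch theorem,
\[
\ve\nu_x=\ve h_xd_0\ \text{ on }V_1,\qquad\ve h_xq_i=\ve q_{i,x}.
\]
Extend $h_x$ by zero on the generators of positive excess. The first equation then holds on all of $\LV$, since both sides are $\ve$-derivations vanishing on $V_e$ for $e\ne1$. By Lemma~\ref{lift} we may alter $h_x$ so that
\begin{equation}\label{wtone}
\nu_x=d_0h_x+h_xd_0,\qquad h_xq_i-q_{i,x}\in d_0(\LV)\qquad(x\in Z(1)).
\end{equation}

\smallskip
\emph{Higher weights.} Let $\mathfrak g$ be the Lie algebra of derivations of degree zero commuting with $d_0$, modulo coboundaries. Put
\[
\omega_w=\sum_{x\in Z(w)}x\otimes[\nu_x]\in Z(w)\otimes\mathfrak g .
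\]
We have shown that $\omega_1=0$. Suppose that some $\omega_w$ is nonzero, and take $w$ minimal. The component of $d^2=0$ in $\Lambda^2Z\otimes\LV$ expresses $(d\otimes1)\omega_w$ through brackets of the $\omega_{w'}$ with $w'<w$. So $\omega_w$ lies in $H^1(B)\otimes\mathfrak g$, and $w=2$.

Let $\gamma$ be a loop around a point at infinity. By (1) and Theorem~\ref{main} its monodromy has finite order. By Proposition~\ref{top}(1) the derivation $\sum\gamma(x)\nu_x$ is a coboundary, and so is its component of weight $-2$. Thus all the residues of $\omega_2$ vanish. A class in $H^1(B)$ without residues has weight one, so $\omega_2=0$, a contradiction.

\smallskip
\emph{Conclusion.} We now have $\nu_x=d_0h_x+h_xd_0$ for every $x$. We may take $h_x$ to lower weights by the weight of $x$, and \eqref{wtone} still holds. If $x$ has weight at least two, then $h_x$ lowers the excess, so $h_xq_i=0$.

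For any loop $\gamma$, the sum $h=\sum\gamma(x)h_x$ is finite on each element of $\LV$. It defines a section $1+\theta h$ for the mapping torus over $\gamma$, and by \eqref{wtone} this section preserves the Pontryagin classes. By Proposition~\ref{top}(2) every element of the monodromy group has finite order. By Theorem~\ref{sullivan} the group is finite.
\end{proof}

\begin{rem}
A smooth connected quasi-projective variety of positive dimension contains a smooth affine curve whose fundamental group maps onto its own. Applied to such a curve, Theorem~\ref{glob} decides the finiteness of the monodromy group over a base of any dimension.
\end{rem}

\end{document}
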